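\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Lipschitz factorization of supercritical Sobolev mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we show that a supercritical Sobolev mapping becomes Lipschitz after a change of variables in its domain. More precisely, if $p>n$, $Y$ is any metric space, and $f\colon\R^n\to Y$ is continuous with an upper gradient in $L^p$, then $f=L\circ g$, where $L$ is Lipschitz and $g$ is a homeomorphism of $\R^n$ with Lipschitz inverse. One can take $g\in W^{1,q}_\loc$ for any prescribed $q<p$, and the factorization fails for $p=n$. It follows that a proper geodesic space satisfies a quadratic isoperimetric inequality if and only if it is Lipschitz $1$-connected. We also prove an endpoint result, which solves Guth's sponge problem for topological embeddings: every bounded open subset of $\R^n$ embeds in a ball of comparable volume in such a way that no curve is shortened.
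\end{abstract}

\maketitle

\section{Introduction}

Sobolev mappings with values in a metric space appear whenever area or energy is minimized in a nonsmooth target, and their theory is by now well developed (see for instance \cite{HKST,Res}). A variational argument typically produces a mapping whose gradient is integrable to a power slightly above the dimension of the domain. Many questions in metric geometry and geometric measure theory, however, ask for a Lipschitz mapping. The usual link between the two classes is Lipschitz truncation \cite{Liu,Haj}: a Sobolev mapping is Lipschitz outside a small set. The values on the small set are then lost, and in a general target there may be nothing to replace them with.

For curves nothing has to be lost, because an absolutely continuous curve becomes Lipschitz when it is parametrized by arc length. We prove the corresponding statement in every dimension. Our starting point is the recent theorem of Alvarado and Chrontsios-Garitsis \cite{ACG} that, for $p>n$, the continuous Sobolev mappings on $\R^n$ are exactly the $(p,1-n/p)$-compactly H\"older mappings, which are defined by distances alone. That class grew out of the study of dimension distortion \cite{GV,Kau,BMT}, where supercritical Sobolev mappings behave very differently from Lipschitz ones. We show that the whole difference can be placed in a homeomorphism of the domain.

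Throughout the paper $n\geq2$. A function $w$ is a \emph{gradient bound} of a continuous mapping $f\colon\R^n\to Y$ if $|\nabla(\psi\circ f)|\leq w$ for every $1$-Lipschitz $\psi\colon Y\to\R$. Every upper gradient in $L^p_\loc$ is one; see Section~2. Our first main result is the following.

\begin{theorem}\label{thmA}
Let $n<q<p<\infty$ and $0<\eps\leq1$. Suppose $w\colon\R^n\to[0,\infty)$ is measurable and
$$
E:=\int_{\{w>1\}}w^p\,dx<\infty .
$$
Then there are a homeomorphism $h$ of $\R^n$ and an open set $W$ with the following properties, where $C=C(n,p,q,\eps)$.
\begin{enumerate}[label=(\roman*)]
\item If $Y$ is any metric space and $f\colon\R^n\to Y$ is continuous with gradient bound $\max\{w,1\}$, then $f\circ h$ is $(1+\eps)$-Lipschitz. In particular, $h$ is $(1+\eps)$-Lipschitz.
\item The map $h$ is the identity outside $W$. Moreover, $|W|\leq CE$, and every point of $W$ lies within distance $CE^{1/n}$ of $\{w>1\}$.
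\item $h^{-1}\in W^{1,q}_\loc(\R^n\colon\R^n)$ and $\int_W\|Dh^{-1}\|^q\,dx\leq CE$.
\end{enumerate}
\end{theorem}

If $f$ has an upper gradient $\varrho\in L^p$ and $\lambda>0$, the choice $w=\varrho/\lambda$ makes $f\circ h$ a $(1+\eps)\lambda$-Lipschitz mapping that agrees with $f$ outside a set of measure at most $C\lambda^{-p}\int\varrho^p$. This is the estimate of Lipschitz truncation, but now no value of $f$ is lost. In the notation of \cite{ACG} we obtain the following characterization.

\begin{corollary}\label{cor:CH}
Let $V$ be a Banach space and $n<q<p<\infty$. Let $\mathcal F^q$ be the class of compositions $L\circ g$, where $L\colon\R^n\to V$ is locally Lipschitz and $g\in W^{1,q}_\loc$ is a homeomorphism of $\R^n$ with Lipschitz inverse. Then
$$
CH^{p,1-n/p}(\R^n\colon V)\subset\mathcal F^q\subset CH^{q,1-n/q}(\R^n\colon V).
$$
\end{corollary}

In particular, a single homeomorphism $g$ satisfies $\dim_Hg(S)\geq\dim_Hf(S)$ for all $S\subset\R^n$. Hence every increase of dimension achieved by a $W^{1,p}$ mapping, such as the random mappings of \cite{Kau,BMT}, is also achieved by a $W^{1,q}$ homeomorphism of $\R^n$. We do not know whether one can take $q=p$, or whether $g$ can be chosen quasiconformal.

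Theorem~\ref{thmA} is false for $p=n$ (see Theorem~\ref{thm:example}). Nevertheless, the critical exponent can be reached when $w$ is a multiple of an indicator function. This is our second main result.

\begin{theorem}\label{thmB}
There is $C=C(n)$ with the following property. If $U\subset\R^n$ is open with finite measure and $\lambda\geq1$, then there is a homeomorphism $g$ of $\R^n$ that has a $2$-Lipschitz inverse, is the identity outside an open set of measure at most $C\lambda^n|U|$, and satisfies
$$
|g(x)-g(y)|\geq\lambda|x-y|\qquad\text{whenever }|x-y|<\dist(x,\R^n\setminus U).
$$
Consequently, every bounded open set $U\subset\R^n$ admits a topological embedding into a ball of volume $C|U|$ that does not decrease the length of any curve.
\end{theorem}

Guth's sponge problem \cite{Guth} asks whether every open set of sufficiently small volume admits an expanding embedding into the unit ball. Theorem~\ref{thmB} gives such an embedding for bounded sets, with no dependence on the diameter. Our embeddings have locally $1$-Lipschitz inverses, but we do not prove that they can be taken smooth.

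We record two geometric applications. A Lipschitz $1$-connected space satisfies a quadratic isoperimetric inequality, and the converse is recorded as an open question in \cite{Coh}. Lytchak, Wenger and Young \cite{LWY} proved that a quadratic isoperimetric inequality yields $\alpha$-H\"older fillings for every $\alpha<1$. Their higher integrability theorem and Theorem~\ref{thmA} give $\alpha=1$.

\begin{corollary}\label{cor:iso}
A proper geodesic metric space satisfies a quadratic isoperimetric inequality if and only if it is Lipschitz $1$-connected.
\end{corollary}

David and Semmes \cite{DS} showed that uniformly rectifiable sets can be parametrized by mappings whose gradients are controlled by an $A_1$ weight. If one only wants to cover the set, the weight can be removed. We write $\mathbb B$ for the closed unit ball of $\R^n$.

\begin{corollary}\label{cor:images}
\begin{enumerate}[label=(\alph*)]
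\item If $p>n$ and $f\colon\mathbb B\to Y$ is continuous with gradient bound $w\in L^p(\mathbb B)$, then $f(\mathbb B)$ is the image of $\mathbb B$ under a $C(n,p)\|w\|_{L^p}$-Lipschitz mapping.
\item If $\Sigma\subset\R^d$ is uniformly $n$-rectifiable, then every set $\Sigma\cap B(y,r)$ is contained in the image of a single $Cr$-Lipschitz mapping $\mathbb B\to\R^d$, where $C$ is independent of $y$ and $r$.
\end{enumerate}
\end{corollary}

The closest earlier constructions that we know of are planar and concern the Jacobian. Alberti, Cs\"ornyei and Preiss \cite{ACP} cover a small planar set by thin Lipschitz strips, and Fischer and Kneuss \cite{FK} use such coverings to build planar homeomorphisms whose Jacobian exceeds a given function. Theorem~\ref{thmA} requires a lower bound on the \emph{smallest} singular value, so a small set has to be expanded also along the curves and surfaces that it contains. It is essential that the bound is one-sided, since Bishop \cite{Bis} found an $A_1$ weight that is not comparable to any quasiconformal Jacobian.

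We now outline the proofs. A contact set argument for a Brenier potential stretches a small set in at least one direction at almost every point, without contracting any direction. We have no control over the direction. We therefore repeat the stretching on a bounded number of nested neighborhoods of the set, and between two stretchings we insert a small random perturbation. With high probability the stretched directions then span $\R^n$. The use of widely separated scales to add positive terms to the pull-back metric goes back to Nash and Kuiper \cite{Nash,Kui}. Since the losses are as small as we please, the procedure can be iterated on the set where it failed, which gives Theorem~\ref{thmA}. For Theorem~\ref{thmB} we add a step that makes the expansion almost conformal with high probability, so that almost no volume is wasted.

The paper is organized as follows. Section~2 contains the background. Theorem~\ref{thmA} and Corollary~\ref{cor:CH} are proved in Section~3, and Theorem~\ref{thmB} in Section~4. Section~5 contains the two applications, and Section~6 the example for $p=n$.

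\section{Background}

We write $|S|$ for Lebesgue measure, $\mathbf 1_S$ for the indicator function, and $I$ for the identity matrix. For an $n\times n$ matrix $F$, let $\|F\|$ be the operator norm, $\ell(F):=\min_{|e|=1}|Fe|$, and $F^{-T}:=(F^{-1})^T$. We set $J_g:=|\det Dg|$.

We use the chain rule and the change of variables formula for bi-Lipschitz homeomorphisms of $\R^n$ without comment. If such a map satisfies $\ell(Dg)\geq\lambda$ a.e., then $g^{-1}$ is $\lambda^{-1}$-Lipschitz. Two Lipschitz maps that agree on a set have the same derivative a.e.\ on that set. If $h$ is $2$-Lipschitz and is the identity outside an open set $W$, then
\begin{equation}\label{eq:disp}
|h(x)-x|\leq3\dist(x,\R^n\setminus W)\leq C(n)|W|^{1/n}.
\end{equation}

\subsection{Sobolev-type mappings}

\begin{definition}
Let $Y$ be a metric space and let $f\colon\R^n\to Y$ be continuous. A function $w\in L^1_\loc$ is a \emph{gradient bound} of $f$ if, for every $1$-Lipschitz $\psi\colon Y\to\R$, we have $\psi\circ f\in W^{1,1}_\loc$ and $|\nabla(\psi\circ f)|\leq w$ a.e. For a mapping on a closed ball, this is required in the interior.
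\end{definition}

An upper gradient in $L^p_\loc$ is a gradient bound, and a continuous mapping into a Banach space $V$ has a gradient bound in $L^p_\loc$ if and only if it belongs to the Newtonian space $N^{1,p}_\loc(\R^n\colon V)$; see \cite[Ch.~7]{HKST}. For $p>n$, these mappings form the compactly H\"older class $CH^{p,1-n/p}(\R^n\colon V)$, by \cite[Theorem~1.1]{ACG}. This is all we need about that class.

\subsection{Whitney cubes and sparse sets}

For an open set $\Omega$ of finite measure, put $r_\Omega(x):=\dist(x,\R^n\setminus\Omega)$. We use the following objects from \cite[Ch.~VI]{Ste}. The dyadic Whitney cubes $Q$ of $\Omega$ satisfy $\diam Q\leq\dist(Q,\R^n\setminus\Omega)\leq4\diam Q$. The cubes $Q^*:=\frac98Q$ have bounded overlap and carry a smooth partition of unity $\{\phi_Q\}$ with $|\nabla\phi_Q|\leq C/\diam Q$. There is a Lipschitz function $\tilde r_\Omega$ on $\R^n$, smooth in $\Omega$, such that $r_\Omega/C\leq\tilde r_\Omega\leq r_\Omega/2$ and $|D^k\tilde r_\Omega|\leq C_kr_\Omega^{1-k}$.

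For $0<\theta<1$, the \emph{$\theta$-cubes} of $\Omega$ are obtained by cutting each Whitney cube into $2^{kn}$ equal cubes, where $\theta/2<2^{-k}\leq\theta$. Their sides are comparable to $\theta r_\Omega$, and their dilates $Q^*$ again have bounded overlap. The center of a cube $Q$ is denoted by $x_Q$.

\begin{definition}
An open set $\Omega'\subset\Omega$ is \emph{$\theta$-sparse in $\Omega$} if
$$
|\Omega'\cap B(x,r_\Omega(x))|\leq(\theta r_\Omega(x))^n\qquad\text{for all }x\in\Omega .
$$
\end{definition}

\begin{lemma}\label{le:sparse}
Let $0<\theta<1$. Every open set $\Omega'$ of finite measure is $\theta$-sparse in an open set $\Omega$ such that $|\Omega|\leq C\theta^{-n}|\Omega'|$ and every point of $\Omega$ is within distance $C|\Omega|^{1/n}$ of $\Omega'$. Here $C=C(n)$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of all open balls $B$ with $|\Omega'\cap B|>c\theta^n|B|$, where $c=c(n)$ is small. The distance bound is clear, and the measure bound is the weak type inequality for the maximal function. If $x\in\Omega$, then $B(x,2r_\Omega(x))$ is not contained in $\Omega$, so it is not one of these balls. This gives the sparseness.
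\end{proof}

\section{Proof of the factorization of Sobolev mappings}

We first construct a small monotone vector field whose derivative is nontrivial on a given set of small measure.

\begin{lemma}\label{le:field}
Let $S\subset\R^n$ be bounded and open. There is a Lipschitz map $v\colon\R^n\to\R^n$ with $|v|\leq C(n)|S|^{1/n}$ such that $Dv$ is symmetric and $0\leq Dv\leq I$ a.e., and $\tr Dv\geq1$ a.e.\ in $S$.
\end{lemma}

\begin{proof}
Assume $S\neq\emptyset$, and choose $R$ with $|B(0,R)|=2^n|S|$. By Brenier's theorem \cite{Bre}, there is a convex $R$-Lipschitz function $u$ on $\R^n$ whose gradient pushes normalized Lebesgue measure on $S$ to normalized Lebesgue measure on $B(0,R)$. By McCann's Jacobian equation \cite[Theorem~4.4]{McC}, there is a set $S_0$ of full measure in $S$ at whose points $u$ has a second order Taylor expansion with $\det D^2u=2^n$. At these points $D^2u$ has an eigenvalue at least $2$.

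Define
$$
k(y):=\max_{z\in\R^n}\bigl(u(y+z)-\tfrac12|z|^2\bigr).
$$
This function is convex and $R$-Lipschitz. Let $\Pi$ be its proximal map, so that $\Pi(x)=y$ if and only if $x-y\in\partial k(y)$. By Moreau's theorem \cite{Mor}, both $\Pi$ and $v:=\id-\Pi$ are $1$-Lipschitz gradients of convex functions on $\R^n$. Thus $Dv$ is symmetric and $0\leq Dv\leq I$ a.e. Also $|v|\leq R$, because $v(x)\in\partial k(\Pi(x))$.

Suppose that $k$ is differentiable at $y=\Pi(x)$, and let $z$ be a maximizer in the definition of $k(y)$. We have $k(y')\geq u(y+z)-\frac12|y+z-y'|^2$ for all $y'$, with equality at $y'=y$. Hence $\nabla k(y)=z$, and so $x=y+z$. The maximality of $z$ now reads
$$
u(x+\zeta)\leq u(x)+z\cdot\zeta+\tfrac12|\zeta|^2\qquad\text{for all }\zeta\in\R^n,
$$
which shows that $x\notin S_0$. Since $k$ is differentiable a.e., it follows that $|\Pi(S_0)|=0$. By the area formula, $\det(I-Dv)=0$ a.e.\ in $S$. Therefore $Dv$ has the eigenvalue $1$ a.e.\ in $S$.
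\end{proof}

\begin{remark}
The proof is the contact set argument of Alexandrov, Bakelman and Pucci, applied to a Brenier potential. The map $\Pi$ is close to the identity and collapses $S$ to a null set. Such maps are the subject of a problem of Laczkovich, whose planar case is treated in \cite{ACP}. We claim no priority for Lemma~\ref{le:field}.
\end{remark}

Next we localize this field and make it smooth on the small set.

\begin{lemma}\label{le:local}
Let $\Omega'$ be $\theta$-sparse in $\Omega$. There are a Lipschitz map $v\colon\R^n\to\R^n$ and a field $H$ of symmetric matrices on $\Omega$ such that $0\leq H\leq I$ in $\Omega$, $\tr H\geq1$ in $\Omega'$, and
$$
|v|\leq C\theta r_\Omega,\qquad\|Dv-H\|\leq C\theta\quad\text{a.e.\ in }\Omega .
$$
Moreover, $v$ is smooth in $\Omega'$, where $|D^kv|\leq C_k(\theta r_{\Omega'})^{1-k}$ for $k\geq1$. The constants depend only on $n$ and $k$.
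\end{lemma}

\begin{proof}
For each Whitney cube $Q$ of $\Omega$, let $v_Q$ be given by Lemma~\ref{le:field} for the interior of $\Omega'\cap Q^*$. Since $Q^*\subset B(x_Q,r_\Omega(x_Q))$, we have $|v_Q|\leq C\theta\diam Q$. The fields
$$
v_0:=\sum_Q\phi_Qv_Q,\qquad H_0:=\sum_Q\phi_QDv_Q
$$
have all the required properties almost everywhere, except for the smoothness. Fix a smooth probability density $\varphi$ supported in the unit ball, and set
$$
v(x):=\int v_0\bigl(x+\theta\tilde r_{\Omega'}(x)y\bigr)\varphi(y)\,dy .
$$
Define $H$ from $H_0$ by the same formula. Nothing changes outside $\Omega'$, and for $x\in\Omega'$ the average is taken over a ball contained in $B(x,r_{\Omega'}(x)/2)$. Differentiating $\theta\tilde r_{\Omega'}$ contributes at most $C\theta$ to $Dv$. Finally, $v_0$ is $C$-Lipschitz, so the $k$-th derivatives of $(x,s)\mapsto\int v_0(x+sy)\varphi(y)\,dy$ are at most $C_ks^{1-k}$. The last assertion follows by the chain rule.
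\end{proof}

We will compose a bounded number of maps that depend on a small parameter $\beta>0$, and we need all estimates to be polynomial in $\beta$. The following convention keeps track of this. An \emph{exponent} is a positive number that may depend on $n$, on the integer parameters of the construction, and on exponents chosen earlier. It never depends on $\beta$, on the open sets, or on random choices. We always assume that $\beta$ is small in terms of $n$ and the integer parameters.

\begin{definition}
A smooth function $\phi$ on $\Omega$, with scalar or matrix values, is \emph{moderate on $\Omega$} if there are exponents $a_k$ such that $|D^k\phi|\leq\beta^{-a_k}r_\Omega^{-k}$ for all $k\geq0$. A bi-Lipschitz homeomorphism $g$ of $\R^n$ is \emph{tame on $\Omega$} if it is smooth in $\Omega$ and $Dg$ is moderate on $\Omega$.
\end{definition}

A function that is moderate on $\Omega$ is moderate on every open $\Omega'\subset\Omega$. By the chain rule, if $g$ is tame on $\Omega$, $\Psi$ is tame on $\Omega'\subset\Omega$, and $|\Psi-\id|\leq r_\Omega/2$, then $g\circ\Psi$ is tame on $\Omega'$.

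Our two basic operations are as follows. The first one stretches a sparse set.

\begin{lemma}\label{le:stretch}
Let $g$ be tame on $\Omega$ with $\ell(Dg)\geq1/2$ there, and let $t\geq0$ be a moderate function on $\Omega$. There is an exponent $a$ with the following property. If $\Omega'$ is $\beta^a$-sparse in $\Omega$ and $H$ is given by Lemma~\ref{le:local}, then there is a map $g'$, tame on $\Omega'$ and equal to $g$ outside $\Omega$, such that
$$
\|Dg'-Dg-t(Dg)^{-T}H\|\leq\beta\qquad\text{a.e.\ in }\Omega .
$$
\end{lemma}

\begin{proof}
Put $G:=(Dg)^TDg\geq I/4$, and note that $tG^{-1}$ is moderate on $\Omega$. Let $v$ be given by Lemma~\ref{le:local} with $\theta=\beta^a$. Define $\Psi:=\id+tG^{-1}v$ in $\Omega$ and $\Psi:=\id$ elsewhere. In this proof $O(\sigma)$ denotes a quantity bounded by $\beta^{a-a_0}$, for some exponent $a_0$ that does not depend on $a$. We have
$$
|\Psi-\id|\leq\tau r_\Omega\quad\text{with }\tau=O(\sigma),\qquad D\Psi=I+tG^{-1}H+O(\sigma)\quad\text{a.e.\ in }\Omega .
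$$
In particular, $\Psi$ is Lipschitz.

To see that $\Psi$ is bi-Lipschitz, take $x,y$ with $r_\Omega(x)\geq r_\Omega(y)$. If $|x-y|\geq4\tau r_\Omega(x)$, then $|\Psi(x)-\Psi(y)|\geq|x-y|/2$. Otherwise $y$ lies in $B(x,4\tau r_\Omega(x))$. For a.e.\ $z$ in this ball,
$$
G(x)D\Psi(z)=G(x)+t(z)H(z)+O(\sigma).
$$
If $a$ is large, the symmetric part of this matrix is at least $I/8$. Hence $|G(x)(\Psi(x)-\Psi(y))|\geq|x-y|/8$. Since $G$ is bounded, $\Psi$ is bi-Lipschitz, and it is onto by invariance of domain.

The Leibniz rule, the bounds on $v$ and the inequality $r_{\Omega'}\leq r_\Omega$ show that $\Psi$ is tame on $\Omega'$. So is $g':=g\circ\Psi$. Finally,
$$
Dg'=(Dg\circ\Psi)D\Psi=Dg\,(I+tG^{-1}H)+O(\sigma),
$$
and $Dg\,G^{-1}=(Dg)^{-T}$. It remains to take $a$ large.
\end{proof}

The second operation perturbs the derivative at random.

\begin{lemma}\label{le:shake}
Let $g$ be tame on $\Omega$, and let $\chi\colon\Omega\to[0,1]$ be moderate. There are a random matrix field $Z$ on $\Omega$ with $\|Z\|\leq1$, and a random map $g'$, tame on $\Omega$ and equal to $g$ outside $\Omega$, such that
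$$
\|Dg'-Dg\,(I+\beta\chi Z)\|\leq\beta\qquad\text{in }\Omega .
$$
For every $x\in\Omega$ and all unit vectors $\xi,e$, the random variable $\xi\cdot Z(x)e$ has a density bounded by $C(n)$. The field $Z$ depends on $g$ and $\chi$ only through their exponents.
\end{lemma}

\begin{proof}
Let $Q$ range over the $\beta^a$-cubes of $\Omega$, and let $\eta_Q$ be rescaled copies of a fixed smooth function, equal to $1$ on $Q$ and supported in $Q^*$. Let $Z_Q$ be matrices whose entries are all independent and uniformly distributed in $[-c,c]$. Put
$$
z(x):=\sum_Q\eta_Q(x)Z_Q(x-x_Q),\qquad Z:=Dz .
$$
If $c=c(n)$ is small, then $\|Z\|\leq1$. For $x\in Q$, the matrix $Z(x)$ is the sum of $Z_Q$ and a matrix independent of $Z_Q$, which gives the density bound.

Let $\Psi:=\id+\beta\chi z$ in $\Omega$ and $\Psi:=\id$ elsewhere. We have $|z|\leq C\beta^ar_\Omega$. Thus, for a large exponent $a$, the map $\Psi-\id$ is $2\beta$-Lipschitz, and both $z\otimes\nabla\chi$ and $Dg\circ\Psi-Dg$ are smaller than any prescribed power of $\beta$. Hence $g':=g\circ\Psi$ has the required properties.
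\end{proof}

We now combine the two operations. Fix positive integers $K$ and $M>2n$, a map $g_0$ that is tame on $\Omega_0$, and a moderate $\chi\colon\Omega_0\to[0,1]$. A \emph{run} consists of $KM$ rounds, divided into $K$ consecutive groups of $M$ rounds, and uses open sets $\Omega_0\supset\Omega_1\supset\dots\supset\Omega_{KM}$. In round $k$ we first apply Lemma~\ref{le:shake} on $\Omega_{k-1}$, with a field $Z_k$ independent of all earlier choices. We then apply Lemma~\ref{le:stretch} to the pair $\Omega_k\subset\Omega_{k-1}$, with
$$
t_k:=\beta^{-2i-5}\chi\qquad\text{if round $k$ belongs to group }i.
$$
This requires $\Omega_k$ to be $\beta^{a_k}$-sparse in $\Omega_{k-1}$. The exponents $a_1,a_2,\dots$ are determined in this order, and they do not depend on the sets. We may therefore choose the sets afterwards, starting from the smallest one and using Lemma~\ref{le:sparse}. Neither the sets nor the fields $H_k$ of Lemma~\ref{le:local} are random.

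\begin{lemma}\label{le:run}
Suppose that $3/4\leq\ell(Dg_0)\leq\|Dg_0\|\leq\beta^{-K}$ in $\Omega_0$. Then the run is well defined. Its outcome $g$ is tame on $\Omega_{KM}$ and equals $g_0$ outside $\Omega_0$, and the following hold at a.e.\ $x\in\Omega_0$.
\begin{enumerate}[label=(\alph*)]
\item $\ell(Dg)\geq(1-\beta^{2/3})\ell(Dg_0)$ and $\|Dg\|\leq\beta^{-2K-6}$.
\item If $\chi(x)=0$, then $\|Dg-Dg_0\|\leq2KM\beta$.
\item Suppose $\chi(x)=1$, and let $i\leq K$ be the largest integer with $x\in\Omega_{iM}$. With probability at least $1-\beta^{M-2n}$,
$$
\|Dg\|\leq2\|Dg_0\|+\beta^{-i-8},\qquad\text{and}\qquad\ell(Dg)\geq\beta^{-i}\ \text{ if }i\geq1 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_k$ be the derivative at $x$ after $k$ rounds, and let $P_k:=I+\beta\chi(x)Z_k(x)$. For a.e.\ $x\notin\Omega_{k-1}$ we have $F_k=F_{k-1}$. For any invertible $F$ and any vector $e$,
$$
|(F+tF^{-T}H)e|^2=|Fe|^2+2t\,e\cdot He+t^2|F^{-T}He|^2 .
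$$
As long as all singular values are at least $1/2$, the errors in Lemmas~\ref{le:stretch} and~\ref{le:shake} are relative errors of size $C\beta$. Hence, for a.e.\ $x\in\Omega_{k-1}$ and all $e$,
\begin{align}
|F_ke|^2&\geq(1-C\beta)\bigl(|F_{k-1}P_ke|^2+2t_k\,e\cdot H_ke\bigr),\label{eq:lower}\\
\|F_k\|&\leq(1+C\beta)\bigl(\|F_{k-1}\|+t_k/\ell(F_{k-1})\bigr).\label{eq:upper}
\end{align}
In particular, each operation multiplies $\ell$ by a factor of at least $1-C\beta$. So $\ell$ stays above $1/2$, the run is well defined, and (a) follows. Part (b) is immediate from the two lemmas.

For (c), fix a group $j\leq i$ and number its rounds $1,\dots,M$. Since $\tr H_k(x)\geq1$, there are nonrandom unit vectors $\xi_k$ with $H_k(x)\geq n^{-1}\xi_k\otimes\xi_k$. For a unit vector $e$, put $e_M:=e$ and $e_k:=P_{k+1}e_{k+1}$, so that $1/2\leq|e_k|\leq2$. Iterating \eqref{eq:lower}, we see that the derivative $F$ at the end of the group satisfies
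\begin{equation}\label{eq:span}
|Fe|^2\geq n^{-1}\beta^{-2j-5}\sum_{k=1}^M(\xi_k\cdot e_k)^2 .
\end{equation}

Say that the group \emph{fails} if some unit vector $e$ has $|\xi_k\cdot e_k|\leq\beta^2$ for all $k$. Fix a $\beta^2/2$-net in the unit sphere with at most $C\beta^{-2(n-1)}$ points. If the group fails, then some $e$ in the net has $|\xi_k\cdot e_k|\leq2\beta^2$ for all $k$. For fixed $e$ and $k<M$,
$$
\xi_k\cdot e_k=\xi_k\cdot e_{k+1}+\beta\,\xi_k\cdot Z_{k+1}(x)e_{k+1},
$$
and $e_{k+1}$ depends only on $Z_{k+2},\dots,Z_M$. Given these fields, the probability that $|\xi_k\cdot e_k|\leq2\beta^2$ is at most $C\beta$, by Lemma~\ref{le:shake}. So the probability that one of the first $i$ groups fails is at most
$$
CK\beta^{-2(n-1)}(C\beta)^{M-1}\leq\beta^{M-2n}.
$$

Suppose that none of them fails. By \eqref{eq:span}, $\ell\geq2\beta^{-j}$ at the end of each group $j\leq i$, and hence $\ell\geq\beta^{-j}$ from then on. In a group $j\leq i+1$ we therefore have $t_k/\ell(F_{k-1})\leq2\beta^{-j-6}$, and later groups do not change the derivative at $x$. The bound on $\|Dg\|$ follows from \eqref{eq:upper}.
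\end{proof}

\begin{definition}
Let $U$ be an open set of finite measure. A \emph{$(\beta,N)$-deformation at $U$} is a random bi-Lipschitz homeomorphism $g$ of $\R^n$ that satisfies $\ell(Dg)\geq1-\sqrt\beta$ a.e.\ and is the identity outside a nonrandom open set $V\supset U$, called its \emph{support}. We require that $|V|\leq\beta^{-N}|U|$ and that every point of $V$ is within distance $(\beta^{-N}|U|)^{1/n}$ of $U$.
\end{definition}

A single run gives the following.

\begin{proposition}\label{pr:rough}
Given positive integers $K$ and $m$, there are $N$ and $\beta_0>0$ with the following property. Let $0<\beta\leq\beta_0$ and $A:=\beta^{-K}$. At every open set $U$ of finite measure there is a $(\beta,N)$-deformation $g$ with $\|Dg\|\leq\beta^{-2K-6}$ such that, for a.e.\ $x\in\R^n$, with probability at least $1-\beta^m$,
$$
\|Dg(x)\|\leq\beta^{-9}\min\{\ell(Dg(x)),A\},\qquad\text{and}\qquad\ell(Dg(x))\geq A\ \text{ if }x\in U .
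$$
\end{proposition}

\begin{proof}
Apply Lemma~\ref{le:run} with $g_0=\id$, $\chi=1$, $M=m+2n$ and $\Omega_{KM}=U$. The support is $V=\Omega_0$, and the bounds on $V$ follow from $KM$ applications of Lemma~\ref{le:sparse}.
\end{proof}

Lastly, we record how a deformation $g$ acts on a weight $w$. Define $w^g$ by
$$
w^g(g(x)):=\frac{(1-\sqrt\beta)\,w(x)}{\ell(Dg(x))}\leq w(x),
$$
with the value $0$ on the null set where $Dg$ does not exist or violates its lower bound. If $w$ is a gradient bound of $f$, then $(1-\sqrt\beta)^{-1}w^g$ is a gradient bound of $f\circ g^{-1}$. Moreover, $\{w^g>1\}\subset g(\{w>1\})$, so for every $s>0$,
\begin{equation}\label{eq:update}
\int_{\{w^g>1\}}(w^g)^s\leq\int_{\{w>1\}}w^s\,J_g\,\ell(Dg)^{-s}.
\end{equation}

We are now ready to prove the first main result.

\begin{proof}[Proof of Theorem~\ref{thmA}]
The case $E=0$ is trivial, so after a dilation we may assume that $E=1$. Let $\delta:=(p-q)/7$, and fix $s\geq p/\delta$ and an integer $K\geq(18p+1)/\delta$. For $g$ as in Proposition~\ref{pr:rough}, put $\kappa_g:=\|Dg\|^q/J_g$. On the event described there,
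$$
\kappa_g\leq\beta^{-9q}A^{q-n},\qquad J_g\leq\beta^{-9n}A^n,\qquad J_g\,\ell(Dg)^{-p}\leq\beta^{-9n}A^{n-p}\ \text{ in }U.
$$
Outside that event, the three quantities are bounded by a power of $1/\beta$ that does not depend on $m$. We can therefore fix $m$ so large that, for small $\beta$,
\begin{equation}\label{eq:moments}
3\,\EE\bigl[J_g\,\ell(Dg)^{-p}\bigr]\leq A^{n-p+\delta}\ \text{ a.e.\ in }U,\qquad
3\,\EE\bigl[\kappa_g^sJ_g\bigr]\leq A^{(q-n+2\delta)s}\ \text{ a.e.}
\end{equation}
Let $\beta_j:=2^{-j}\beta_0$ for $j\geq1$, with $\beta_0$ so small that also $\prod_j(1-\sqrt{\beta_j})^{-1}\leq1+\eps$. Put $A_j:=\beta_j^{-K}$ and $T_j:=A_1\cdots A_{j-1}$. Since $\log T_j$ grows quadratically in $j$, any fixed power of $1/\beta_j$ is at most $CT_j^\delta$.

\smallskip
\noindent\textbf{Step 1: The iteration.}
Start with $w_1:=\max\{w,1\}$ and $\rho_1:=1$. Suppose that $w_j$ and $\rho_j$ are given, and that the set $S_j:=\{w_j>1\}$ satisfies
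\begin{equation}\label{eq:Ej}
E_j:=\int_{S_j}w_j^p\leq T_j^{\,n-p+\delta}.
\end{equation}
Choose an open set $U_j\supset S_j$ in the $2^{-j}$-neighborhood of $S_j$, with $|U_j|\leq2T_j^{\,n-p+\delta}$. Apply Proposition~\ref{pr:rough} at $U_j$ with $\beta=\beta_j$. Let $V_j$ be the support, and put $W_j:=V_1\cup\dots\cup V_j$. For a realization $g_j$, define
$$
w_{j+1}:=w_j^{g_j},\qquad\rho_{j+1}\circ g_j:=\rho_j\kappa_{g_j}.
$$
Note that $g_j(W_j)=W_j$. By \eqref{eq:update}, \eqref{eq:moments}, Fubini's theorem and Markov's inequality, we can choose the realization so that both
\begin{equation}\label{eq:choice}
E_{j+1}\leq A_j^{n-p+\delta}E_j\qquad\text{and}\qquad\|\rho_{j+1}\|_{L^s(W_j)}\leq A_j^{q-n+2\delta}\|\rho_j\|_{L^s(W_j)} .
\end{equation}
This preserves \eqref{eq:Ej}. The supports satisfy
\begin{equation}\label{eq:Vj}
|V_j|\leq\beta_j^{-N}|U_j|\leq CT_j^{\,n-p+2\delta},
\end{equation}
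and every positive power of the right-hand side is summable in $j$.

\smallskip
\noindent\textbf{Step 2: The limit.}
Let $\Phi_1:=\id$, $\Phi_{j+1}:=g_j\circ\Phi_j$ and $h_j:=\Phi_j^{-1}$. The maps $h_j$ are $(1+\eps)$-Lipschitz. By \eqref{eq:disp}, applied to $g_j^{-1}$, both $|\Phi_{j+1}-\Phi_j|$ and $|h_{j+1}-h_j|$ are at most $C|V_j|^{1/n}$. Hence $h_j$ converges uniformly to a homeomorphism $h$, and $\Phi_j$ converges uniformly to $h^{-1}$.

The map $h$ is the identity outside $W:=\bigcup_jV_j$, and $|W|\leq C$. Since $S_{j+1}\subset g_j(U_j)\subset V_j$, every point of $W$ is within distance $\sum_j\bigl(2^{-j}+(\beta_j^{-N}|U_j|)^{1/n}\bigr)\leq C$ of $S_1$. This proves (ii).

Let $f$ be as in (i), and let $u:=\psi\circ f$ with $\psi$ $1$-Lipschitz. Then
$$
|\nabla(u\circ h_j)|\leq(1+\eps)w_j\leq(1+\eps)(1+w_j\mathbf 1_{S_j}).
$$
We have $\|w_j\mathbf 1_{S_j}\|_{L^1}\leq E_j\to0$, and $u\circ h_j\to u\circ h$ locally uniformly. So the distributional gradient of $u\circ h$ is bounded by $1+\eps$. Taking for $\psi$ the distance to an arbitrary point of $Y$ proves (i).

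\smallskip
\noindent\textbf{Step 3: The Sobolev bound.}
Since $\rho_{j+1}=1$ a.e.\ outside $W_j$, induction in \eqref{eq:choice} gives
$$
\|\rho_j\|_{L^s(W_j)}\leq T_j^{\,q-n+2\delta}\sum_{i\leq j}|V_i|^{1/s}\leq CT_j^{\,q-n+2\delta}.
$$
By the chain rule, $\|D\Phi_j\|^q\leq(\rho_j\circ\Phi_j)J_{\Phi_j}$. H\"older's inequality, \eqref{eq:Vj} and $p/s\leq\delta$ now yield
$$
\int_{\Phi_j^{-1}(V_j)}\|D\Phi_{j+1}\|^q\leq\beta_j^{-(2K+6)q}\int_{V_j}\rho_j
\leq CT_j^{\,\delta}\,T_j^{\,q-n+2\delta}\,T_j^{\,n-p+3\delta}=CT_j^{-\delta}.
$$
Outside $\Phi_j^{-1}(V_j)$ we have $D\Phi_{j+1}=D\Phi_j$ a.e. Therefore $\sup_j\int_W\|D\Phi_j\|^q\leq C$, and (iii) follows by weak compactness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CH}]
A mapping in $\mathcal F^q$ has a gradient bound in $L^q_\loc$, which gives the second inclusion. For the first, let $f$ have a gradient bound $\varrho\in L^p_\loc$. Choose a function $\lambda\geq1$, constant on each cube of the unit grid, so large that $w:=\varrho/\lambda\in L^p(\R^n)$. Let $h$ be given by Theorem~\ref{thmA}.

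Let $\eta\in C_c^\infty(\R^n)$ be equal to $1$ on a ball $B$, and let $\psi\colon V\to\R$ be $1$-Lipschitz. The gradient of $\eta\cdot(\psi\circ f-\psi(f(0)))$ is at most $C\max\{w,1\}$, with $C$ independent of $\psi$. By (i), $f\circ h$ is Lipschitz on $h^{-1}(B)$. Hence we may take $L=f\circ h$ and $g=h^{-1}$.
\end{proof}

\section{Expanding embeddings of sets of small volume}

At the exponent $p=n$, the factor $\beta^{-9n}$ that Proposition~\ref{pr:rough} produces in \eqref{eq:update} can no longer be absorbed. We remove it by correcting the derivative on most of each small cube, using the following elementary construction.

\begin{lemma}\label{le:cube}
Let $Q=[-1,1]^n$ and $\gamma:=\beta^{9n+3}$. Let $\Lambda$ be a symmetric matrix with eigenvalues in $[\beta^{11},2\beta]$. There is a diffeomorphism $\Psi$ of $Q$ that is the identity near $\partial Q$ and equals $\Lambda$ on $(1-\gamma)Q$, such that
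$$
\beta^b\leq\ell(D\Psi)\leq\|D\Psi\|\leq\beta^{-b},\qquad|D^k\Psi|\leq\beta^{-b_k}.
$$
The integers $b$ and $b_k$ depend only on $n$ and $k$.
\end{lemma}

\begin{proof}
Let $\zeta$ be an even smooth function, nonincreasing on $[0,1]$, equal to $1$ on $[0,1-\gamma]$ and to $0$ near $1$, with $|\zeta^{(k)}|\leq C_k\gamma^{-k}$. For $\beta^{11}\leq\lambda\leq1$, consider the map that replaces the coordinate $x_i$ by
$$
x_i-(1-\lambda)\zeta(x_1)\cdots\zeta(x_n)\,x_i
$$
and leaves the other coordinates unchanged. The derivative of this expression in $x_i$ is at least $\lambda$. So the map is a diffeomorphism of $Q$ with bounds of the required form, and it sends $(1-\gamma)Q$ into itself. Composing $n$ such maps realizes any diagonal matrix with entries in $[\beta^{11},1]$.

First realize the matrix $(4n)^{-1}I$. Then realize $4n\Lambda$ in the cube of side $n^{-1/2}$, centered at $0$, whose edges are parallel to eigenvectors of $\Lambda$. The composition is the desired map.
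\end{proof}

\begin{proposition}\label{pr:conf}
There are positive constants $c<1$, $k$, $N$ and $\beta_0$, depending only on $n$, with the following property. Let $0<\beta\leq\beta_0$ and $A:=\beta^{-k}$. At every open set $U$ of finite measure there is a $(\beta,N)$-deformation $g$ such that
$$
\EE\bigl[J_g\,\ell(Dg)^{-s}\bigr]\leq(1+2\beta)A^{n-s}\qquad\text{a.e.\ in $U$, for }s=n\pm c .
$$
\end{proposition}

\begin{proof}
With $b$ and $\gamma$ as in Lemma~\ref{le:cube}, set
\begin{gather*}
K:=b+2,\qquad k:=K-1,\qquad K':=2K+6+b,\qquad N_1:=2K'+6,\\
c:=1/N_1,\qquad m:=nN_1+4,\qquad M:=m+2n.
\end{gather*}
We perform a run with $K$ groups, then a correction, and then a run with $K'$ groups. The sets are
$$
\Omega_0\supset\dots\supset\Omega_{KM}=:\Omega\supset\dots\supset\Omega_{(K+K')M}=U .
$$
As before, they are chosen by Lemma~\ref{le:sparse} once all exponents are known.

The first run starts from the identity and has $\chi=1$. Its outcome $g_1$ is tame on $\Omega$. By Lemma~\ref{le:run}, for a.e.\ $x\in\Omega$, the singular values of $Dg_1(x)$ lie in $[\beta^{-K},\beta^{-K-9}]$ with probability at least $1-\beta^m$.

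For the correction, translate the dyadic grid by an independent random vector, uniformly distributed in a dyadic cube of side larger than $\sup r_\Omega$. Form the $\beta^a$-cubes of $\Omega$ in this grid, with an exponent $a$ so large that $Dg_1$ oscillates by at most $\beta$ on each of them. The cube $Q(x)$ containing a given $x\in\Omega$ has one of $C(n)$ possible side lengths. For each fixed side length, the position of $x$ in the corresponding cube of the grid is uniformly distributed. Hence
\begin{equation}\label{eq:layer}
\mathbb P\bigl(x\in\lambda_2Q(x)\setminus\lambda_1Q(x)\bigr)\leq C(\lambda_2-\lambda_1)\qquad\text{for }0<\lambda_1<\lambda_2\leq1 .
\end{equation}
Call a cube $Q$ \emph{good} if the singular values of $F_Q:=Dg_1(x_Q)$ lie in $[\frac12\beta^{-K},2\beta^{-K-9}]$. On each good cube, let $\Psi$ be the rescaled map of Lemma~\ref{le:cube} for
$$
\Lambda_Q:=A\,(F_Q^TF_Q)^{-1/2}.
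$$
Let $\Psi$ be the identity elsewhere, and put $g_2:=g_1\circ\Psi$. Then $g_2$ is tame on $\Omega$ and $\|Dg_2\|\leq\beta^{-K'}$. On a good cube $Q$ we have $\ell(Dg_2)\geq\frac14\beta^{b-K}\geq1$. On $(1-\gamma)Q$, the matrix $Dg_2$ is within $\beta$ of $F_Q\Lambda_Q$, which is $A$ times an orthogonal matrix.

Choose a moderate $\chi\colon\Omega\to[0,1]$ that vanishes on $(1-\gamma)Q$ for every good $Q$, and equals $1$ outside the union of the corresponding cubes $(1-\gamma+\beta^m)Q$. Let $g$ be the outcome of the second run, started from $g_2$ with this $\chi$. By Lemma~\ref{le:run}(a), $g$ is a $(\beta,N)$-deformation at $U$ for some $N=N(n)$, and $\|Dg\|\leq\beta^{-N_1}$.

Fix $s=n\pm c$. For a.e.\ $x\in U$ we must estimate the expectation of
$$
X:=A^{s-n}J_g\,\ell(Dg)^{-s}=\frac{J_g}{\ell(Dg)^n}\left(\frac{\ell(Dg)}{A}\right)^{n-s}.
$$
By the choice of $c$, the second factor is always at most $2/\beta$. We distinguish three cases.

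\smallskip
\noindent\textbf{Case 1: $Q(x)$ is good and $x\in(1-\gamma)Q(x)$.}
By Lemma~\ref{le:run}(b), all singular values of $Dg(x)$ are within $C\beta$ of $A\geq1/\beta$. Thus $X\leq1+\beta$. By \eqref{eq:layer}, this case has probability at least $1-C\gamma$.

\smallskip
\noindent\textbf{Case 2: $\chi(x)=1$ and the event of Lemma~\ref{le:run}(c) occurs in the second run.}
Then $\|Dg\|\leq\beta^{-9}\ell(Dg)$, so $X\leq2\beta^{-9n-1}$. This case has probability at most $C\gamma=C\beta^{9n+3}$.

\smallskip
\noindent\textbf{Case 3: Neither of the above holds.}
Then either $x$ lies in a layer of relative width $\beta^m$, or $\chi(x)=1$ and the event of Lemma~\ref{le:run}(c) does not occur. This has probability at most $C\beta^m$, and we always have $X\leq\beta^{-nN_1-2}=\beta^{2-m}$.

\smallskip
Altogether, $\EE X\leq1+\beta+C\beta^2\leq1+2\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
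Put $T_1:=2\lambda$ and $w_1:=T_1\mathbf 1_U$. After a dilation we may assume that $T_1^n|U|=1$. With the constants of Proposition~\ref{pr:conf}, let $\alpha:=\min\{c/(2N),1/(2k)\}$, and let $T_0=T_0(n)$ be large. Given a weight $w_j$ and a number $T_j\geq1$, set
$$
S_j:=\{w_j>1\},\qquad D_j:=T_j^n\int_{S_j}\Bigl[\Bigl(\frac{w_j}{T_j}\Bigr)^{n-c}+\Bigl(\frac{w_j}{T_j}\Bigr)^{n+c}\Bigr].
$$
Then $D_1=2$, and
\begin{equation}\label{eq:Dj}
|S_j|\leq D_jT_j^{-c},\qquad\int_{S_j}w_j^{n+c}\leq D_jT_j^{c}.
\end{equation}

We stop if $T_j<T_0$. Otherwise, apply Proposition~\ref{pr:conf} with $\beta_j:=T_j^{-\alpha}$ at an open set $U_j\supset S_j$ of measure at most $2\max\{D_j,1\}T_j^{-c}$. Call the support $V_j$. For a realization $g_j$, put
$$
w_{j+1}:=w_j^{g_j},\qquad T_{j+1}:=\beta_j^kT_j=T_j^{1-\alpha k}.
$$
By \eqref{eq:update}, $\EE D_{j+1}\leq(1+2\beta_j)D_j$, and we choose a realization that satisfies the same bound.

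The process stops at some index $j_*$. Read backwards, the numbers $T_j$ with $j<j_*$ are at least $T_0^{(1-\alpha k)^{-i}}$, $i=0,1,\dots$. So if $T_0$ is large, then
$$
\prod_{j<j_*}(1-\sqrt{\beta_j})^{-1}\leq\frac43,\qquad D_j\leq4,\qquad\sum_{j<j_*}|V_j|\leq8\sum_{j<j_*}T_j^{-c/2}\leq C .
$$
By \eqref{eq:Dj}, the weight $w_{j_*}$ satisfies the hypothesis of Theorem~\ref{thmA} with $p=n+c$ and $E\leq4T_0^c$. Let $h_*$ be the resulting homeomorphism for $q=n+c/2$ and $\eps=1/2$, and set
$$
h:=g_1^{-1}\circ\dots\circ g_{j_*-1}^{-1}\circ h_*,\qquad g:=h^{-1}.
$$
Then $h$ is $2$-Lipschitz and is the identity outside an open set of measure at most $C$. Moreover, $u\circ h$ is $2$-Lipschitz whenever $w_1$ is a gradient bound of $u$. For $x\in U$, apply this to $u(y):=2\lambda\max\{r_U(x)-|y-x|,0\}$. If $|x-y|<r_U(x)$, we obtain
$$
2\lambda|x-y|=u(x)-u(y)\leq2|g(x)-g(y)| .
$$
This proves the first assertion.

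If $U$ is bounded and nonempty, choose $\lambda\geq1$ with $\lambda^{-1}U\subset B(0,|U|^{1/n})$, and apply the first assertion to $\lambda^{-1}U$. The embedding $x\mapsto g(x/\lambda)$ does not decrease the length of any curve in $U$. By \eqref{eq:disp}, its image lies in $B(0,C|U|^{1/n})$.
\end{proof}

\section{Lipschitz discs and Lipschitz images}

A metric space $Y$ is \emph{Lipschitz $1$-connected} if there is $C$ such that every $\lambda$-Lipschitz loop $\gamma\colon S^1\to Y$ extends to a $C\lambda$-Lipschitz map of the closed unit disc. It satisfies a \emph{quadratic isoperimetric inequality} if there is $C$ such that every Lipschitz loop $\gamma$ is the trace of a $W^{1,2}$ map of the disc with area at most $C\operatorname{length}(\gamma)^2$.

We use the following result of Lytchak, Wenger and Young \cite[Section~3]{LWY}. If a proper geodesic space $Y$ satisfies a quadratic isoperimetric inequality, then there are $p>2$ and $C'$, depending only on the isoperimetric constant, such that every $1$-Lipschitz loop in $Y$ extends to a continuous map of the closed disc with a gradient bound of $L^p$-norm at most $C'$.

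\begin{proof}[Proof of Corollary~\ref{cor:iso}]
If $Y$ is Lipschitz $1$-connected, we fill the constant speed parametrization of a loop and attach a reparametrizing annulus of zero area. This gives a quadratic isoperimetric inequality.

Conversely, suppose that $Y$ satisfies such an inequality. Its constant does not change when the metric is rescaled, so it is enough to extend a $1$-Lipschitz loop $\gamma$. Let $f$ be the extension given by the result above, and set $f(x):=\gamma(x/|x|)$ for $|x|>1$. Then $f\colon\R^2\to Y$ is continuous and has a gradient bound $w$ that equals $1$ outside the disc and satisfies $\int_{\{w>1\}}w^p\leq C$. Let $h$ be given by Theorem~\ref{thmA} with $\eps=1$. By (ii), $h(x)=x$ for $|x|\geq R$, where $R\geq1$ depends only on the isoperimetric constant. Hence $x\mapsto f(h(Rx))$ is a $2R$-Lipschitz extension of $\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:images}]
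(a) After rescaling the metric of $Y$, we may assume that $\|w\|_{L^p}=1$. For $|x|>1$, set $f(x):=f(x/|x|^2)$ and $w(x):=|x|^{-2}w(x/|x|^2)$. The extended mapping has the same image and has gradient bound $w$. Since $p>n$, we have $\int_{\R^n}w^p\leq2$. Let $h$ be given by Theorem~\ref{thmA} with $\eps=1$. By \eqref{eq:disp}, $h(R\mathbb B)\supset\mathbb B$ for some $R=R(n,p)$. So $x\mapsto f(h(Rx))$ is a $2R$-Lipschitz map of $\mathbb B$ onto $f(\mathbb B)$.

(b) By \cite{DS}, there are a weight $\omega\in A_1(\R^n)$ and a continuous map $z\colon\R^n\to\R^{d+1}$ whose image contains $\Sigma\times\{0\}$, such that
$$
|\nabla z|\leq C\omega^{1/n}\qquad\text{and}\qquad\omega\bigl(z^{-1}(B(y,r))\bigr)\leq Cr^n\quad\text{for all }y,r.
$$
By the reverse H\"older inequality for $\omega$ and part (a), for every closed ball $B$ the set $z(B)$ is the image of $\mathbb B$ under a $C\omega(B)^{1/n}$-Lipschitz map.

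For each $x\in z^{-1}(B(y,r))$, let $B_x$ be the closed ball centered at $x$ with $\omega(B_x)=r^n$. Then $z(B_x)\subset B(y,Cr)$, so a disjoint family of these balls has at most $C$ members. Let $B_1,\dots,B_k$ be a maximal disjoint family. Since $\omega$ is doubling, two balls $B_x$ that meet have comparable radii. Thus the balls $CB_i$ cover $z^{-1}(B(y,r))$. Parametrize the sets $z(CB_i)$ by $Cr$-Lipschitz maps on $k$ uniformly separated balls in $\mathbb B$. Extending by Kirszbraun's theorem and projecting to $\R^d$ completes the proof.
\end{proof}

\section{Example of a critical Sobolev function with no factorization}

We close with a standard oscillating function, which shows that the condition $p>n$ in Theorem~\ref{thmA} is sharp.

\begin{theorem}\label{thm:example}
There is a continuous $u\in W^{1,n}(\R^n)$ such that $u\circ h$ is not locally Lipschitz for any homeomorphism $h$ of $\R^n$.
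\end{theorem}

\begin{proof}
For $0<|x|<\exp(-e^\pi)$, put $s(x):=\log\log(1/|x|)$ and $u(x):=\sin(s(x))/s(x)$. Set $u:=0$ elsewhere. Then $u$ is continuous, and
$$
|\nabla u(x)|\leq\frac1{|x|\log(1/|x|)}\qquad\text{for }0<|x|<\exp(-e^\pi).
$$
Since $n\geq2$, the right-hand side is in $L^n$ on this ball, and so $u\in W^{1,n}(\R^n)$.

Let $h$ be a homeomorphism and let $e$ be a unit vector. The segment from $h^{-1}(e)$ to $h^{-1}(0)$ is mapped by $h$ to a curve that crosses each of the spheres $\{s=k\pi/2\}$, $k\geq3$. On these spheres $|u|$ alternates between $0$ and $2/(k\pi)$. Hence $u\circ h$ has infinite variation on the segment, and it is not locally Lipschitz.
\end{proof}

\end{document}
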